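# Upper Ricci curvature bounds are $C^0$-closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a closed manifold the inequality $\mathrm{Ric}\le\kappa$ passes to smooth uniform limits of Riemannian metrics. The same holds for every convex upper curvature bound under which the scalar curvature controls the full curvature tensor. Hence metrics of negative Ricci curvature are not $C^0$-dense, contrary to a commonly quoted form of Lohkamp's $h$-principle.

As applications, we determine the $C^0$-closure of every convex upper curvature bound in dimension three, and we show that a metric of nonpositive Ricci curvature on a torus is flat once it is uniformly close to a flat metric.

## 1. Introduction

In Gromov's theory of partial differential relations [G1], a basic test for flexibility is whether the solutions of a relation are $C^0$-dense. For curvature conditions the answer depends on where they are imposed. Bär and Hanke [BH] deduce from their local flexibility lemma that every metric is a $C^1$-limit of $C^{1,1}$-metrics with prescribed constant curvature on an open dense set. Here we consider inequalities which are required to hold everywhere.

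Four of the six classical curvature bounds are known to survive uniform limits of metrics. For $\sec\ge\kappa$, $\sec\le\kappa$ and $\mathrm{Ric}\ge\kappa$ this is comparison geometry. For $\mathrm{scal}\ge\kappa$ it is a theorem of Gromov [G2], reproved by Bamler [Ba]. In contrast, the metrics with $\mathrm{scal}\le\kappa$ are $C^0$-dense in dimensions $n\ge3$, by Lohkamp [L2]; see [W] for a recent refinement. We show that the sixth bound is rigid. All metrics in this article are smooth and $n\ge3$.

**Theorem 1.1.** *Let $M$ be a closed $n$-manifold and let $\kappa\in\mathbb R$. Let $g_i$ be metrics on $M$ with $\mathrm{Ric}_{g_i}\le\kappa g_i$ which converge uniformly to a metric $g$. Then $\mathrm{Ric}_g\le\kappa g$.*

**Remark 1.2.** Lohkamp proved that every such manifold carries metrics of negative Ricci curvature [L1]. His density theorem [L2], as it is usually quoted, asserts that the metrics with $\mathrm{Ric}<\kappa$ are dense both in the Hausdorff topology and in the $C^0$-topology. Theorem 1.1 contradicts the second assertion. We have not traced the discrepancy to a particular step of [L2]. There is no conflict with the existence, contractibility and Hausdorff density theorems, nor with the results on scalar curvature.

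Let $\mathscr R_n$ denote the space of algebraic curvature tensors on $\mathbb R^n$.

**Definition 1.3.** A nonempty closed convex $O(n)$-invariant set $K\subset\mathscr R_n$ is a *coercive upper bound* if there is an $A>0$ with $|R|\le A(A-\mathrm{scal}(R))$ for all $R\in K$.

**Theorem 1.4.** *Let $K$ be a coercive upper bound. Let $g_i$ be metrics on a closed $n$-manifold with $\mathrm{Rm}_{g_i}\in K$ everywhere which converge uniformly to a metric $g$. Then $\mathrm{Rm}_g\in K$ everywhere.*

For $n=3$ the Ricci tensor determines the curvature tensor, so Theorem 1.4 contains Theorem 1.1 in this dimension. Near flat metrics there is even a gap.

**Theorem 1.5.** *There is a $\delta(n)>0$ with the following property. If $g_0$ is a flat metric on $T^n$, and $g$ satisfies $|g-g_0|_{g_0}\le\delta(n)$ and $\mathrm{Ric}_g\le0$, then $g$ is flat.*

In particular, Lohkamp's compactly supported deformations of the Euclidean metric with negative Ricci curvature on a ball cannot be made uniformly small.

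**Remark 1.6.** As in [Ba], we regularize by the Ricci flow. That argument, like the almost preservation results of [BCW], concerns conditions which the flow preserves. Ours are not preserved. The flow only satisfies $|\mathrm{Rm}|\le\varepsilon/t$, so the reaction term in the curvature equation is not integrable in time.

We therefore enlarge $K$ slightly to a strictly convex set. Where the direction of the curvature varies at scale $\sqrt t$, diffusion outweighs reaction. Where it does not vary, the Bianchi identity forces the curvature to depend on at most two variables, and these configurations can be treated directly. This use of a differential constraint follows the study of singular measures in [DR]. A similar alternative for heat extensions of constrained measures occurs in [St].

Section 2 reduces the problem to an averaged maximum principle, Proposition 2.4, and provides weighted estimates. Section 3 describes the blow-up limits. We prove Proposition 2.4 in Section 4 and the theorems in Section 5, and give applications in Section 6. Two auxiliary lemmas are proved in the appendices. For Theorem 1.4, and hence for dimension three, one may skip Lemma 3.1, Step 3 in the proof of Lemma 3.3, and Step 4 in Section 4.

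## 2. Gauge functions and weighted estimates

We treat Theorems 1.1 and 1.4 together.

**Setting 1.** We are in one of the following cases:

▷ *Case (Rm):* $E=\mathscr R_n$, the set $K$ is a coercive upper bound, and $R_g=\mathrm{Rm}_g$;

▷ *Case (Ric):* $n\ge4$, $E$ is the space of symmetric bilinear forms, $K=\{S\le\kappa\}$, and $R_g=\mathrm{Ric}_g$.

Let $\hat K\subset E\oplus\mathbb R$ be the closed cone generated by $K\times\{1\}$. Put
$$\rho(R,a)=c_K\,a-\mathrm{scal}(R),$$
with $c_K$ so large that $|Y|\le C\rho(Y)$ for all $Y\in\hat K$.

Tensors are read in orthonormal frames. The letters $c,C$ denote positive constants depending only on $n$ and $K$. Further dependence is indicated by subscripts. The following lemma is proved in Appendix A.

**Lemma 2.1.** *For every small $\eta>0$ there is an $O(n)$-invariant function $\psi:E\oplus\mathbb R\to\mathbb R$, positively homogeneous of degree one and smooth away from $0$, such that:*

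1. *$\psi-\eta|\cdot|$ is convex and $|d\psi|\le C$;*
2. *$\mathrm{dist}(Y,\hat K)-C\eta|Y|\le\psi(Y)\le2\,\mathrm{dist}(Y,\hat K)-\eta|Y|$;*
3. *$|Y|\le C\rho(Y)+\eta^{-1}\psi(Y)$;*
4. *in Case (Rm), $\psi(\pm R_0,0)\ne0$, where $R_0$ is the curvature tensor of $S^2\times\mathbb R^{n-2}$.*

**Definition 2.2.** An *$\varepsilon$-flow* is a smooth Ricci flow $g(t)$, $t\in[0,T]$, on a closed $n$-manifold $M$ such that $T\le\varepsilon$ and, for $t>0$:

(a) $|\mathrm{Rm}|\le\varepsilon/t$, and the injectivity radius is at least $\sqrt t/\varepsilon$;

(b) for some smooth map $u:M\times[0,T]\to\mathbb R^N$,
$$|u^*g_{\rm eucl}-g(t)|\le\varepsilon,\qquad |\partial_tu|+|\nabla^2u|+\sqrt t\,|\nabla^3u|\le\varepsilon/\sqrt t .$$

Shi's estimates [Sh] give $|\nabla^k\mathrm{Rm}|\le C_k\varepsilon t^{-1-k/2}$. Let $\nabla_t$ be the metric time derivative, given by $\nabla_t\xi=\partial_t\xi-\mathrm{Ric}(\xi)$ on vector fields, and let $\Box=\nabla_t-\Delta$. Along the flow we put
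$$Y=(R_{g(t)},1),\qquad P=Y/|Y|,\qquad D=|Y|\,|\nabla P|^2,$$
and we abbreviate $\rho=\rho(Y)$, $\psi=\psi(Y)$. Note that $1\le|Y|\le C\varepsilon/t$.

We have $\Box Y=B(\mathrm{Rm},Y)$ for a fixed bilinear map $B$. In Case (Ric),
$$B(\mathrm{Rm},(S,a))=(2R_{ikjl}S_{kl},0),$$
where $R_{ijij}$ is sectional curvature. The Hessian of the norm, evaluated on $\nabla Y$, equals $D$. Hence
$$\Box|Y|=-D+O(|\mathrm{Rm}||Y|),\qquad \Box\psi\le Q-\eta D,\qquad Q:=d\psi_Y\big(B(\mathrm{Rm},Y)\big).\tag{2.1}$$

**Definition 2.3.** A positive Lipschitz function $v$ on $M$ is a *$k$-weight at time $t$* if $|\nabla\log v|_{g(t)}\le k/\sqrt t$. The flow is *$\psi$-negative at time $t$* if $\int\psi\,v\,dV_t\le0$ for all $4$-weights $v$ at time $t$.

**Proposition 2.4.** *For every sufficiently small $\eta>0$ there is an $\varepsilon>0$ such that each $\varepsilon$-flow with $R_{g(0)}\in K$ is $\psi$-negative at all times $t\in(0,T]$.*

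In the rest of this section and in Section 3, $\varepsilon$ is small and $g(t)$ is an $\varepsilon$-flow which is $\psi$-negative on $(0,T]$. By Lemma 2.1(3),
$$\int|Y|\,v\,dV_t\le C\int\rho\,v\,dV_t\qquad\text{for all $4$-weights $v$ at time $t$.}\tag{2.2}$$

Between times $t\le s$, distances and volume forms change by a factor of at most $(s/t)^{1/16}$. Every tensor field $A$ satisfies
$$\nabla_t\nabla A=\nabla\nabla_tA+\mathrm{Ric}*\nabla A+\nabla\mathrm{Ric}*A.\tag{2.3}$$
If $|\nabla_tA|\le C\varepsilon t^{-1}|A|+\beta$, then Gronwall's inequality gives
$$|A|(x,t)\le(s/t)^{1/16}|A|(x,s)+\int_t^s(r/t)^{1/16}\beta(x,r)\,dr.\tag{2.4}$$

**Lemma 2.5.** *Let $v_s$ be a $4$-weight at time $s$. Let $v$ solve $(\partial_t+\Delta)v=0$ with $v(s)=v_s$. Then, for $0<t\le s$:*

1. *$|\nabla\log v|\le4s^{-1/2}(s/t)^{1/16}$;*
2. *$c\,v_s\le v(t)\le Cv_s$;*
3. *$\int|Y|(t)\,v_s\,dV_t\le C(s/t)^{1/16}\int|Y|(s)\,v_s\,dV_s$.*

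*Proof.* The Bochner formula gives $(\nabla_t+\Delta)\nabla v=2\mathrm{Ric}(\nabla v)$. Thus, weakly,
$$(\partial_t+\Delta)|\nabla v|\ge-C\varepsilon t^{-1}|\nabla v|,\tag{2.5}$$
and (1) follows from the maximum principle.

A partition of unity at scale $\sqrt s$ yields a smooth function $h$ on $M$ with $|h-\log v_s|+\sqrt s\,|\nabla h|+s|\nabla^2h|\le C$ at time $s$. By (2.3) and (2.4), at time $t$ we have
$$|\nabla h|^2+|\nabla^2h|\le Ct^{-3/4}s^{-1/4}.$$
Hence constant multiples of $\exp\big(h\pm C\int_t^sr^{-3/4}s^{-1/4}dr\big)$ are barriers for $v$. This proves (2).

By (1), $v(t)$ is a $4$-weight at time $t$. By (2.2), $I(t)=\int\rho v\,dV_t$ is therefore comparable to $\int|Y|v\,dV_t$. Consequently
$$|I'|=\Big|\int(\Box\rho-\mathrm{scal}\cdot\rho)\,v\,dV_t\Big|\le C\varepsilon I/t .$$
Integration and (2) give (3). ∎

We dominate the curvature by the two functions
$$m(x,t)=t^{-n/2}\int e^{-2d_t(x,y)/\sqrt t}\,|Y|(y,t)\,dV_t(y),$$
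$$\sigma(x,t)=t^{-3/4}\Big(\varepsilon T^{-1/4}+\int_t^Ts^{-1/4}m(x,s)\,ds\Big).$$
The function $m(\cdot,t)$ is a $2$-weight at time $t$. The function $t^{3/4}\sigma$ is nonincreasing in $t$. We also put
$$\tau(t)=t^{-3/4}T^{1/4}(T-t)^{-1/2},$$
so that $\tau\ge t^{-3/4}T^{-1/4}\ge1/T$ and $\int_0^T\tau\,dt\le C$.

**Lemma 2.6.** *The following estimates hold.*

1. *$m(x,t)\le C(s/t)^nm(x,s)$ for $t\le s$, and $t^{k/2}|\nabla^kY|\le C_km$ for $k\ge0$.*
2. *$\int m^2v\,dV_t\le C\int|Y|^2v\,dV_t$ for every $1$-weight $v$ at time $t$.*
3. *$m+|\mathrm{Rm}|\le C\sigma$ and $\sigma\le C\varepsilon/t$.*

*Proof.* Apply Lemma 2.5(3) to $v_s=e^{-2d_s(x,\cdot)/\sqrt s}$. Since $d_s/\sqrt s\le d_t/\sqrt t$, this gives the first part of (1). It also bounds the mean of $|Y|$ over $B_s(x,\sqrt s)\times[s/2,s]$ by $Cm(x,s)$. Interior estimates for the linear system $\Box Y=B(\mathrm{Rm},Y)$ now give the second part.

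Assertion (2) follows from the Cauchy–Schwarz inequality, Fubini's theorem and the volume estimate $\int e^{-d_t(x,y)/\sqrt t}dV_t(x)\le Ct^{n/2}$.

We have $m\le C\varepsilon/t$, and hence $\sigma\le C\varepsilon/t$. For $t\ge T/2$ this also gives $m\le C\sigma$. For $t\le T/2$ use (1) with $s\in[t,2t]$ instead. Finally, the first variation of the curvature tensor reads
$$\nabla_tR_{ijkl}=\nabla_i\nabla_kR_{jl}+\nabla_j\nabla_lR_{ik}-\nabla_i\nabla_lR_{jk}-\nabla_j\nabla_kR_{il}+\mathrm{Ric}*\mathrm{Rm}.\tag{2.6}$$
So (2.4), with $s=T$ and $\beta=Cm/t$, yields $|\mathrm{Rm}|\le C\sigma$. ∎

The last lemma of this section is proved in Appendix B. Its constant does not depend on the partition.

**Lemma 2.7.** *Let $v$ be as in Lemma 2.5 with $s=T$. Let $(\chi_j)$ be a finite smooth partition of unity on $M$, and let $v_j$ solve $(\partial_t+\Delta)v_j=0$ with $v_j(T)=\chi_jv(T)$. Then $\sum_j|\nabla v_j|\le C\sqrt t\,\tau v$.*

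## 3. Blow-up limits

In Case (Ric), let $G(Y)=S-\frac12\mathrm{tr}(S)\,\mathrm{id}$ be the Einstein tensor of $Y=(S,a)$. Let $\Sigma$ be the set of unit vectors $P=(S,0)$ with $\psi(P)=0$ and $\dim\ker G(P)=2$. In Case (Rm), put $\Sigma=\emptyset$.

**Lemma 3.1.** *In Case (Ric), let $\eta$ be small and let $P=(S,0)$ be a unit vector with $\psi(P)\le0$. Then $\rho(P)\ge c$, and $\Pi=\ker G(P)$ has dimension at most two. If $P\in\Sigma$, then*
$$S=-\rho(P)\big(\tfrac12\mathrm{id}_\Pi\oplus p\big),$$
*where $p$ is a trace-free form on $\Pi^\perp$ whose largest eigenvalue satisfies $c\eta\le p_{\max}\le|p|\le C\eta$.*

*Proof.* By Lemma 2.1(2) and (3) we have $S\le C\eta$ and $-\mathrm{tr}\,S=\rho(P)\ge c$. On $\Pi$ the form $S$ has the eigenvalue $-\rho(P)/2$. Multiplicity three would give $\mathrm{tr}\,S\le-\frac32\rho(P)+C\eta$, which is impossible.

For $P\in\Sigma$ the decomposition follows. Since $p$ is trace-free and $S\le C\eta$, we get $|p|\le C\eta$. Since $\psi(P)=0$, we get $\eta/2\le\mathrm{dist}(P,\hat K)\le C|p|$. Finally, $p_{\max}\ge c|p|$ because $p$ is trace-free. ∎

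Put $L=\eta^{-4}$. For $t\le T/L$ define
$$\mu(x,t)=m(x,Lt),\qquad q=\rho^2+t\big(\rho\Delta\rho-|\nabla\rho|^2\big).$$
Lemma 2.6(1) gives $|Y|\le C_\eta\mu$ and $|q|\le C_\eta\mu^2$.

**Definition 3.2.** A point $(x,t)$ with $t\le T/L$ is *$\delta$-quiet* if
$$\int_{\delta t}^{Lt}\int_{B_t(x,\sqrt t/\delta)}D\,dV_r\,dr\le\delta\,t^{n/2}\mu(x,t).$$
A point $(x,t)\in M\times(0,T]$ is *critical* if $\mathrm{dist}(P,\Sigma)\le\eta^2$ and $Q\le C_0\eta^3\sigma|Y|$ there.

The constant $C_0=C_0(n,K)$ is determined in the next proof. In Case (Rm) there are no critical points.

**Lemma 3.3.** *Given a small $\eta>0$ and $\gamma>0$, there is a $\delta>0$ such that, if $\varepsilon\le\delta$, the following holds at every $\delta$-quiet point.*

1. *$\psi\le\gamma\mu$ and $q\ge-\gamma\mu^2$.*
2. *If the point is not critical and $|Y|\ge\gamma\mu$, then $q-\rho\psi\ge\delta\mu^2$.*

*Proof.* Suppose there are counterexamples $(x_i,t_i)$ with $\varepsilon_i\le\delta_i\to0$. Put $\mu_i=\mu(x_i,t_i)$.

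*Step 1: The limit.* Rescale parabolically so that $t_i$ becomes $1$. The pointed flows converge to the static flow on $\mathbb R^n\times(0,L]$. By Lemma 2.6(1), a subsequence of $Y/\mu_i$ converges smoothly on compact sets to a solution $Y_\infty$ of the heat equation. Since $m$ is a $2$-weight, $Y_\infty$ grows at most exponentially in space. Its first component satisfies the second Bianchi identity, contracted in Case (Ric). Its last component is constant.

The integrals of $D/\mu_i$ over compact sets tend to zero. By (2.1), $\varphi=|Y_\infty|$ therefore solves the heat equation weakly. Hence $\varphi$ vanishes identically or is everywhere positive.

If $\varphi\equiv0$, both assertions hold for large $i$. So let $\varphi>0$. Then $Y_\infty/\varphi$ is constant in space, because the limit of $D/\mu_i$ vanishes. It is constant in time by the heat equation. Thus
$$Y_\infty=\varphi P_\infty$$
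for a fixed unit vector $P_\infty$.

Test $\psi$-negativity at time $t_i$ with $e^{-4d/\sqrt{t_i}}$, where $d=d_{t_i}(x_i,\cdot)$. Since $|Y|\le C_\eta\mu_ie^{2d/\sqrt{t_i}}$, we may pass to the limit. We obtain $\psi(P_\infty)\le0$, and hence $\rho(P_\infty)>0$.

*Step 2: The Bianchi identity.* Let $\Pi$ be the span of all values of $\nabla\varphi$, and let $k=\dim\Pi$. If the last component of $P_\infty$ is nonzero, then $k=0$. Otherwise we distinguish the two cases.

▷ In Case (Ric) we have $\Pi\subset\ker G(P_\infty)$. Thus $k\le2$ by Lemma 3.1.

▷ In Case (Rm), each $2$-form $\omega=P_\infty(\cdot,\cdot,e_a,e_b)$ satisfies $\zeta\wedge\omega=0$ for all $\zeta\in\Pi$. If $k\ge2$, this forces $k=2$ and $P_\infty$ to be a multiple of $(R_0,0)$, up to rotation. Then $\psi(P_\infty)<0$ by Lemma 2.1(4).

So $\varphi$ is a positive solution of the heat equation in $k\le2$ variables. The Li–Yau inequality [LY] gives $\Delta\log\varphi\ge-k/2$ at time $1$. Therefore
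$$\lim q(x_i,t_i)/\mu_i^2\ge(1-k/2)\,\rho\big(Y_\infty(0,1)\big)^2\ge0 .$$
Thus (1) holds for large $i$, and (2) must fail. This forces $k=2$ and $\psi(P_\infty)=0$, which is a contradiction in Case (Rm).

*Step 3: Case (Ric).* Now $P_\infty=(S,0)\in\Sigma$ and $\gamma\mu_i\le|Y|\le C\sigma$ at $(x_i,t_i)$. We show that $(x_i,t_i)$ is critical for large $i$, which is the desired contradiction.

By Lemma 2.6(3),
$$|\mathrm{Rm}|(x_i,Lt_i)\le CL^{-3/4}\sigma(x_i,t_i)=C\eta^3\sigma(x_i,t_i).$$
Integrating (2.6) over $[t_i,Lt_i]$, we find at $(x_i,t_i)$, for large $i$,
$$|\mathrm{Rm}-\mu_iN|\le C\eta^3\sigma,\qquad N_{abcd}=\Theta_{ac}S_{bd}+\Theta_{bd}S_{ac}-\Theta_{ad}S_{bc}-\Theta_{bc}S_{ad}.$$
Here $\Theta=-\int_1^L\nabla^2\varphi(0,r)\,dr$ is a form on $\Pi$. In particular, $\mu_i|N|\le C\sigma$.

Write $\rho_0=\rho(P_\infty)$. The sectional curvature of $N$ on $\Pi$ is $-\frac12\rho_0\,\mathrm{tr}\,\Theta$, so $\mu_i|\mathrm{tr}\,\Theta|\le C\sigma$. Lemma 3.1 gives $\Theta S=S\Theta=-\frac12\rho_0\Theta$ and $|S|^2=\rho_0^2(\frac12+|p|^2)$. Hence
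$$\big(N_{acbd}S_{cd}\big)_{ab}=|S|^2\Theta+\langle\Theta,S\rangle S-2\Theta S^2=\rho_0^2|p|^2\,\Theta+\langle\Theta,S\rangle S.$$

Let $\ell$ be the restriction of $d\psi_{P_\infty}$ to $E$. Euler's identity gives $\ell(S)=\psi(P_\infty)=0$. It follows that $|\ell(\mathrm{id}_\Pi)|=2|\ell(p)|\le C\eta$. Invariance under $O(\Pi)$ gives $\ell(\Theta)=\frac12\mathrm{tr}(\Theta)\,\ell(\mathrm{id}_\Pi)$. Altogether,
$$\big|d\psi_{P_\infty}\big(B(N,P_\infty)\big)\big|\le C\eta^3|\mathrm{tr}\,\Theta|.$$
Since $P(x_i,t_i)\to P_\infty$, we conclude that $Q\le C_0\eta^3\sigma|Y|$ for large $i$, with $C_0=C_0(n,K)$. ∎

## 4. Proof of Proposition 2.4

The maximum of $\int\psi v\,dV_t$ over the $4$-weights with $\max v=1$ is attained and is continuous in $t>0$. It is negative for small $t$, since $\psi\le-\eta|Y|$ at $t=0$. Suppose it does not stay negative. After decreasing $T$, the flow is $\psi$-negative on $(0,T]$, and some $4$-weight $v_T$ satisfies
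$$\int\psi\,v_T\,dV_T=0.$$
We derive a contradiction.

We choose first $\eta$ small, then a constant $\Lambda$ large, and finally $\varepsilon$ small. Constants $C'$ may depend on all auxiliary parameters, but not on $\varepsilon$ or on the flow.

*Step 1: The test function.* Let $v$ be the solution from Lemma 2.5 with $v(T)=v_T$. Put
$$f(x,t)=\int_t^T\rho(x,s)\,ds,\qquad w=v\,e^{-(\Lambda-1)f/2}.$$
By (2.3), (2.4) and Lemma 2.6, we have $|\nabla f|\le C\sqrt t\,\sigma$ and $|\nabla^2f|\le C\sigma$. Moreover,
$$\partial_t(\Delta f+\rho)=2\langle\mathrm{Ric},\nabla^2f\rangle+\Box\rho=O(\varepsilon m/t).$$
Since $|\rho(T)|\le C\varepsilon/T$, integration gives $|\Delta f+\rho|\le C\varepsilon(\sigma+\tau)$. We also have
$$|\nabla f|^2\le C\varepsilon\sigma,\qquad |\nabla v|\le C\sqrt t\,\tau v,\qquad |\rho+\mathrm{scal}|\le C\varepsilon\tau.$$
These estimates imply
$$|\nabla w|\le C'\sqrt t\,(\sigma+\tau)w,\qquad \big|(\partial_t+\Delta-\mathrm{scal})w-\Lambda\rho w\big|\le C'\varepsilon(\sigma+\tau)w.\tag{4.1}$$

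Put $T_0=T/256$. As $\Lambda\varepsilon$ is small, Lemma 2.5 shows that $w(\cdot,t)$ is a $1$-weight at each time $t\le T_0$. It also shows that
$$c\,(t/s)^{1/16}\le w(x,t)/w(x,s)\le C(s/t)^{1/16}\qquad(t\le s).\tag{4.2}$$

We write
$$[F]_t=\int Fw\,dV_t,\qquad [\![F]\!]=\int_0^T[F]_t\,dt,\qquad Z=[\![\,|Y|^2]\!],\qquad\mathcal D=[\![D]\!].$$
Both $Z$ and $\mathcal D$ are finite, because the flow is smooth. We scale $v_T$ so that
$$\max_t\,[\,|Y|\,]_t=1.\tag{4.3}$$
The symbol $\mathcal E$ stands for any quantity of absolute value at most $C'\varepsilon(1+Z+\mathcal D)$.

*Step 2: Integral estimates.* By (4.2) and Lemma 2.6(2),
$$\int_0^{T_0/r}[m(\cdot,rt)^2]_t\,dt\le CZ\qquad(r\ge1).\tag{4.4}$$
We claim that for every $\gamma>0$ and every measurable function $b$ with $0\le b\le1$,
$$[\![\sigma|Y|b]\!]\le\gamma Z+C_\gamma[\![\,|Y|^2b]\!]+\mathcal E.\tag{4.5}$$

To see this, fix $\lambda>1$ and split the integral defining $\sigma$.

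▷ The constant term and the range $s\ge T_0$ contribute at most $C\varepsilon\tau$ to $\sigma$. By (4.3) they contribute $\mathcal E$ to the left-hand side.

▷ The range $s\le\min(\lambda t,T_0)$ contributes at most $C\lambda Z^{1/2}[\![\,|Y|^2b]\!]^{1/2}$. This follows by substituting $s=rt$ and using (4.4) and the Cauchy–Schwarz inequality.

▷ For $\lambda t\le s\le T_0$, the product $mw$ is a $3$-weight at time $s$. Hence (4.2), Lemma 2.5(3) and Lemma 2.6(2) give
$$[\,|Y|\,m(\cdot,s)]_t\le C(s/t)^{1/8}[\,|Y|^2]_s .$$
Since $\int_0^{s/\lambda}t^{-3/4}s^{-1/4}(s/t)^{1/8}dt=8\lambda^{-1/8}$, this range contributes at most $C\lambda^{-1/8}Z$.

Choosing $\lambda$ large proves (4.5). In particular, $[\![\sigma|Y|]\!]\le CZ+\mathcal E$. So every integrand bounded by $C'\varepsilon(\sigma+\tau)|Y|$ contributes only $\mathcal E$.

For smooth $F$ with $|F|\le C'|Y|$, estimate (4.1) now gives
$$[F]_s-[F]_0=\int_0^s[\Box F+\Lambda\rho F]_t\,dt+\mathcal E.\tag{4.6}$$

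Put $T_1=T_0/L$. We apply (4.6) to $F=t\rho^2$, which satisfies $|F|\le C\varepsilon|Y|$ and
$$\Box F=q-t\,\mathrm{div}(\rho\nabla\rho)+O(\varepsilon\sigma|Y|).$$
Here $t|\rho\nabla\rho|\le C\varepsilon|Y|/\sqrt t$. Integrating by parts and using (4.1), we obtain
$$\int_0^{T_1}[q]_t\,dt=\mathcal E.\tag{4.7}$$

*Step 3: The main inequality.* Let $\mathcal N$ be the set of points which are not critical, and put $Z'=[\![\,|Y|^2\mathbf 1_{\mathcal N}]\!]$. We have
$$Q\le C_0\eta^3\sigma|Y|+C\sigma|Y|\mathbf 1_{\mathcal N}.$$
By (4.5) there is thus an $A=A_\eta\ge1$, independent of $\Lambda$, such that
$$[\![Q]\!]\le C\eta^3Z+(A-1)Z'+\mathcal E.\tag{4.8}$$

Choose $\gamma_1$ with $A\gamma_1^2\le\eta^3$, and let $\delta_1$ be the corresponding constant from Lemma 3.3. Take $\Lambda$ so large that $A|Y|^2\le\Lambda\delta_1\mu^2$. Then apply Lemma 3.3 again, with a $\gamma$ which is small in terms of $\eta$ and $\Lambda$. We obtain a $\delta\le\delta_1$ such that, at all $\delta$-quiet points,
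$$A|Y|^2\mathbf 1_{\mathcal N}+\Lambda(\rho\psi-q)\le2\eta^3\mu^2,\qquad\Lambda|Y|\psi_+\le\eta^3\mu^2.\tag{4.9}$$
Indeed, at points of $\mathcal N$ with $|Y|\ge\gamma_1\mu$, the first expression is nonpositive by Lemma 3.3(2). At the other points, its first summand is at most $\eta^3\mu^2$. The remaining terms are controlled by Lemma 3.3(1), since $\rho\psi\le0$ wherever $\psi\le0$.

Consider next the points with $t\le T_1$ which are not $\delta$-quiet. There both left-hand sides in (4.9) are at most $C'\mu^2$. Since $\mu\le C\varepsilon/t$,
$$\mu(x,t)^2\le C'\varepsilon\,t^{-1-n/2}\int_{\delta t}^{Lt}\int_{B_t(x,\sqrt t/\delta)}D\,dV_r\,dr.$$
On this cylinder $w$ is comparable to $w(x,t)$. For fixed $(y,r)$, the points $(x,t)$ whose cylinder contains $(y,r)$ form a set of measure at most $C'r^{1+n/2}$. By Fubini's theorem, the points which are not quiet contribute at most $C'\varepsilon\mathcal D$.

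We integrate (4.9) over $t\le T_1$ and use (4.4) and (4.7). For $t\ge T_1$ we use $|Y|^2\le C'\varepsilon\tau|Y|$. The result is
$$AZ'+\Lambda[\![\rho\psi]\!]\le C\eta^3Z+\mathcal E,\qquad\Lambda[\![\,|Y|\psi_+]\!]\le C\eta^3Z+\mathcal E.\tag{4.10}$$

Now apply (4.6) to $F=\psi$. We have $[\psi]_T=0$ and $[\psi]_0\le-\eta[\,|Y|\,]_0$. Together with (2.1), (4.8) and (4.10), this gives
$$\eta[\,|Y|\,]_0+\eta\mathcal D+Z'\le C\eta^3Z+\mathcal E\tag{4.11}$$
for every sufficiently large $\Lambda$.

*Step 4: The critical points.* We claim that, for large $\Lambda$,
$$\eta Z\le C\eta^2Z+C(\mathcal D+Z')+\mathcal E.\tag{4.12}$$
In Case (Rm) this is trivial, because $Z'=Z$. So we consider Case (Ric).

The idea is that at a critical point the flow stretches a direction in $\Pi^\perp$. Persistent stretching is incompatible with the map $u$ of Definition 2.2(b). This is the only place where that map is used.

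*(a) An auxiliary function.* By Lemma 3.1 and Weyl's eigenvalue inequality, there is a $c_0=c_0(n,K)>0$ with the following property. If $P=(S,a)$ is a unit vector with $\mathrm{dist}(P,\Sigma)\le2\eta^2$, then $S$ has a unit eigenvector $e$ such that
$$G(P)e=\alpha e,\qquad\alpha\ge3c_0,\qquad-S(\alpha e,\alpha e)\ge3c_0\eta.\tag{4.13}$$
One takes an eigenvalue of $S$ close to $-\rho\,p_{\max}$.

Choose smooth functions $h_1$ and $h_2$ as follows:

▷ $h_1(r)\ge r$, with $h_1=\frac32c_0$ on $[0,c_0]$ and $h_1(r)=r$ for $r\ge2c_0$;

▷ $0\le h_2\le1$, with $h_2=1$ on $(-\infty,c_0]$ and $h_2=0$ on $[2c_0,\infty)$.

For $Y=(S,a)\ne0$ and $\xi\in\mathbb R^n$ put $X=G(Y)\xi$ and
$$H(Y,\xi)=|Y|\,h_1\!\Big(\frac{|X|}{|Y|}\Big)+\eta^2|Y|\,h_2\!\Big(\frac{-S(X,X)}{\eta|Y|^3}\Big).$$
This function is smooth, $O(n)$-invariant, homogeneous of degree one in $Y$, and at least $|X|$. On $\{|Y|=1,\ |\xi|\le2\}$ its first two derivatives are bounded independently of $\eta$.

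*(b) An evolution equation.* For a unit vector $\mathbf a\in\mathbb R^N$ put $U=\langle\mathbf a,u\rangle/(1+\varepsilon)$, so that $|\nabla U|\le1$. Define a vector field $\xi$ by $\nabla_t\xi=0$ and $\xi(T)=\nabla U(T)$. By (2.3), (2.4) and Lemma 2.6,
$$|\xi|\le1,\qquad|\nabla\xi|\le C\sqrt t\,\sigma,\qquad|\nabla^2\xi|\le C\sigma.$$
Write $G=G(Y)$ and $X=G\xi$, and consider
$$F=H(Y,\xi)-\langle X,\nabla U\rangle,\qquad 0\le F\le C|Y|.$$

The chain rule gives
$$\Box H=H_Y(\Box Y)+H_\xi(\Delta\xi)-H_{YY}(\nabla Y,\nabla Y)+H_{\xi\xi}(\nabla\xi,\nabla\xi)-2\,\mathrm{div}\big(H_\xi(\nabla\xi)\big).$$
By homogeneity, $|H_{YY}(\nabla Y,\nabla Y)|\le CD$.

Next put $\Xi=\xi\otimes\nabla U$ and $z=\partial_tU+\Delta U$. Then $\langle X,\nabla U\rangle=\langle G,\Xi\rangle$, and
$$\Box\langle G,\Xi\rangle=\langle\Box G,\Xi\rangle+\langle G,(\nabla_t+\Delta)\Xi\rangle-2\,\mathrm{div}\langle G,\nabla\Xi\rangle,$$
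$$(\nabla_t+\Delta)\Xi=\Delta\xi\otimes\nabla U+2\nabla_k\xi\otimes\nabla_k\nabla U+\xi\otimes\big(\nabla z+2\mathrm{Ric}(\nabla U)\big).$$
Since $\mathrm{div}\,G=0$, we have $\langle X,\nabla z\rangle=\mathrm{div}(zX)-z\langle G,\nabla\xi\rangle$. Moreover, $|z|+|\nabla^2U|\le C\varepsilon/\sqrt t$. Therefore
$$\Box F=I+O(D+\varepsilon\sigma|Y|)+\mathrm{div}\,W,\qquad|W|\le C\varepsilon|Y|/\sqrt t,\tag{4.14}$$
where
$$I=H_Y(\Box Y)+H_\xi(\Delta\xi)-\big\langle(\Box G)\xi+G\Delta\xi,\nabla U\big\rangle-2\mathrm{Ric}(X,\nabla U).$$

We always have $|I|\le C\sigma|Y|$. Suppose now that $F\le\eta^4|Y|$ at some point. Then, by the definition of $H$,
$$|X|\ge c_0|Y|,\qquad-\mathrm{Ric}(X,X)\ge c_0\eta|Y|^3,\qquad\big|X/|X|-\nabla U\big|\le C\eta^2.$$
The nonnegative function $H-|X|$ is at most $\eta^4$ at $(P,\xi)$. It has bounded second derivatives on a ball of radius $c$ about this point. So its first derivatives at $(P,\xi)$ are at most $C\eta^2$. Hence the first three terms of $I$ cancel up to $C\eta^2\sigma|Y|$. We conclude that
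$$I\ge c\eta|Y|^2-C\eta^2\sigma|Y|\qquad\text{wherever }F\le\eta^4|Y|.\tag{4.15}$$

*(c) Localization.* Let $M'\subset M$ be the compact set where $\mathrm{dist}(P(\cdot,T),\Sigma)\le2\eta^2$. For $y\in M'$ choose $e$ as in (4.13), and take $\mathbf a=du(e)/|du(e)|$. Then $\xi=\nabla U=e+O(\varepsilon)$ at $(y,T)$. Thus $F(\cdot,T)\le C\varepsilon|Y|$ on a neighborhood of $y$.

Cover $M'$ by finitely many such neighborhoods $O_1,\dots,O_J$, with associated functions $F_j$ and $I_j$. Put $O_0=M\setminus M'$. Apply Lemma 2.7 to a subordinate partition of unity, and set $w_j=v_je^{-(\Lambda-1)f/2}$. Then $\sum_jw_j=w$. The computation in Step 1 gives
$$\sum_j|\nabla w_j|\le C'\sqrt t\,(\sigma+\tau)w,$$
$$\sum_j\big|(\partial_t+\Delta-\mathrm{scal})w_j-\Lambda\rho w_j\big|\le C'\varepsilon(\sigma+\tau)w.$$

Integrate (4.14) against $w_j$ and sum over $j\ge1$. The terms at time $0$ are nonnegative, and those at time $T$ add up to at most $C\varepsilon$. Hence
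$$\sum_{j\ge1}\int_0^T\!\!\int(I_j+\Lambda\rho F_j)\,w_j\,dV_t\,dt\le C\mathcal D+\mathcal E.$$

Put $b_0=w_0/w$ and $b=\sum_{j\ge1}\mathbf 1_{\{F_j>\eta^4|Y|\}}\,w_j/w$. Lemma 2.1(3) gives $\rho\ge c|Y|-C\eta^{-1}\psi_+$. By (4.15), the left-hand side is therefore at least
$$\big[\!\big[\,c\eta|Y|^2(1-b_0-b)-C\eta^2\sigma|Y|-C\sigma|Y|b+c\Lambda\eta^4|Y|^2b-C\Lambda\eta^{-1}|Y|\psi_+\big]\!\big].$$
We use (4.10), and (4.5) with $\gamma=\eta^2$. For large $\Lambda$, the fourth term absorbs all negative multiples of $[\![\,|Y|^2b]\!]$. This leaves
$$\eta[\![\,|Y|^2(1-b_0)]\!]\le C\eta^2Z+C\mathcal D+\mathcal E.\tag{4.16}$$

It remains to treat $w_0$. Choose a smooth $O(n)$-invariant function $\chi$ on the unit sphere with values in $[0,1]$. We require $\chi=1$ within distance $\eta^2$ of $\Sigma$ and $\chi=0$ beyond distance $2\eta^2$. Put $F_0=|Y|\chi(P)$. Then $F_0w_0=0$ at time $T$, and $\Box F_0\ge-C_\eta(D+\sigma|Y|)$.

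Integrating against $w_0$ and using (4.10) as before, we get
$$\Lambda[\![\,|Y|F_0b_0]\!]\le C_\eta(\mathcal D+Z)+\mathcal E.$$
At critical points $F_0=|Y|$. Hence, for large $\Lambda$,
$$[\![\,|Y|^2b_0]\!]\le Z'+\eta(\mathcal D+Z)+\mathcal E.$$
Together with (4.16), this proves (4.12).

*Step 5: Conclusion.* Inequalities (4.11) and (4.12) give $\eta Z\le C\eta^2Z+\mathcal E$, with $C$ independent of $\eta$. For small $\eta$ this means $Z=\mathcal E$. Then (4.11) gives $\mathcal D=\mathcal E$ and $[\,|Y|\,]_0=\mathcal E$. For small $\varepsilon$ we can absorb the error terms and obtain
$$Z+\mathcal D+[\,|Y|\,]_0\le C'\varepsilon.$$
Finally, apply (4.6) to $F=|Y|$. By (2.1) and (4.5), for every $s\in[0,T]$,
$$[\,|Y|\,]_s\le[\,|Y|\,]_0+C'Z+\mathcal E\le C'\varepsilon.$$
For small $\varepsilon$ this contradicts (4.3). ∎

## 5. Proofs of the theorems

We use the stability of the Ricci–DeTurck flow under uniformly small perturbations. It goes back to Simon [Si] and Koch–Lamm [KL], and we need it in the following form [BG, Section 3].

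*Let $\bar g(t)$ be a smooth Ricci flow on a closed manifold. There are $\delta',T'>0$ and constants $C_k$ with the following property. Every metric $g'$ with $\delta:=\|g'-\bar g(0)\|_{C^0}<\delta'$ is the initial value of a solution $h(t)$, $t\in[0,T']$, of the Ricci–DeTurck flow with background $\bar g(t)$, and*
$$\big|\bar\nabla^k\big(h(t)-\bar g(t)\big)\big|\le C_k\,\delta\,t^{-k/2}\qquad(k\ge0).\tag{5.1}$$

For the Euclidean background on $\mathbb R^n$ this holds with $T'=\infty$ and dimensional constants, and the solution is unique among small solutions [KL, Section 4]. For smooth initial data the solution is smooth up to $t=0$. If $\Phi_t$ is the flow of the DeTurck vector field, then $\Phi_t^*h(t)$ is the Ricci flow of $g'$.

*Proof of Theorems 1.1 and 1.4.* Fix a small $\eta$ and take $\varepsilon$ from Proposition 2.4. Let $\bar g(t)$ be the Ricci flow of $g$, and let $h_i(t)$ be the solutions starting at $g_i$. In this proof constants may depend on $g$.

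We claim that $\Phi_{i,t}^*h_i(t)$ is an $\varepsilon$-flow on a fixed interval $[0,T]$ for all large $i$. Let $T$ be small and let $\|g_i-g\|_{C^0}\le T$. Then (5.1) gives $|\mathrm{Rm}|\le CT/t$. Balls of radius $r=\sqrt{t/T}$ have volume at least $cr^n$, so the injectivity radius is at least $cr$ by [CGT]. This proves (a) in Definition 2.2.

For (b), choose an isometric embedding $\iota:(M,g)\to\mathbb R^N$ and put $u=\iota\circ\Phi_{i,t}$. The DeTurck vector field is bounded by $C|\bar\nabla h_i|$. So (5.1) gives the required bounds once $T$ is small. This proves the claim.

Let $v$ be any smooth positive function on $M$. For small $t>0$ and large $i$, it is a $4$-weight for $h_i(t)$. Proposition 2.4 gives
$$\int\psi\big(R_{h_i(t)},1\big)\,v\,dV_{h_i(t)}\le0.$$
Let $i\to\infty$, using (5.1), and then let $t\to0$. Since $v$ was arbitrary, $\psi(R_g,1)\le0$ everywhere. By Lemma 2.1(2),
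$$\mathrm{dist}\big((R_g,1),\hat K\big)\le C\eta\,|(R_g,1)|.$$
Letting $\eta\to0$ shows that $R_g\in K$. ∎

*Proof of Theorem 1.5.* Let $K$ be the cone defined by $\mathrm{Ric}\le0$, using Case (Rm) if $n=3$. Fix $\eta$ and $\varepsilon$ as in Proposition 2.4. The solution of [KL] on the universal cover is periodic by uniqueness. Thus the Ricci flow $g(t)$ of $g$ exists for all time, has bounded volume, and satisfies $|\mathrm{Rm}|\le C\delta(n)/t$.

Fix $s>0$ and multiply the metric by a constant $a\le\varepsilon/s$. Pass to a finite cover, obtained by multiplying the lattice by a large integer. On it, the injectivity radius of the flat metric is as large as we wish. The higher derivatives of a suitable isometric embedding of the flat metric are as small as we wish. If $\delta(n)$ is small, the preceding argument shows that we obtain an $\varepsilon$-flow on $[0,as]$.

By Proposition 2.4 we may apply Lemma 2.5(3) with the constant weight. In the original scale it gives
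$$\int\big|(R_{g(t)},a)\big|\,dV_t\le C(s/t)^{1/16}\int\big|(R_{g(s)},a)\big|\,dV_s\qquad(0<t\le s).$$
Let $a\to0$ and then $s\to\infty$. The right-hand side tends to zero. Hence $g(t)$ is Ricci-flat for all $t>0$, and so is $g$. By Bochner's theorem a Ricci-flat torus is flat. ∎

## 6. Applications

### 6.1. Intermediate curvatures

**Corollary 6.1.** *On a closed $n$-manifold, each of the following conditions defines a $C^0$-closed set of smooth metrics:*

▷ *$\sum_{j=1}^k\sec(e_0,e_j)\le\kappa$ for all orthonormal $e_0,\dots,e_k$, where $1\le k\le n-1$;*

▷ *the $k$ largest eigenvalues of the curvature operator have sum at most $\kappa$, where $1\le k<\binom n2$.*

*Proof.* The first condition for $k=n-1$ is Theorem 1.1. Each of the other conditions has the form $\ell_y(R)\le\kappa$ for all $y$. Here $y$ runs through a compact homogeneous space of frames in $\mathbb R^n$ or in $\Lambda^2\mathbb R^n$.

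The linear forms $\ell_y$ have no common kernel, and their mean is a positive multiple of $\mathrm{scal}$. So the mean of $|\ell_y(R)|$ is a norm on $\mathscr R_n$. Averaging the inequality $|\ell_y(R)|\le2|\kappa|-\ell_y(R)$ shows that the condition is coercive. Now apply Theorem 1.4. ∎

### 6.2. A dichotomy in dimension three

**Corollary 6.2.** *Let $K\subsetneq\mathscr R_3$ be nonempty, closed, convex and $O(3)$-invariant. Assume that $K$ is stable under adding tensors of nonpositive sectional curvature. Let $M$ be a closed $3$-manifold.*

▷ *If $K=\{\mathrm{scal}\le\kappa\}$ for some $\kappa$, then the metrics on $M$ with curvature in $K$ are $C^0$-dense.*

▷ *In all other cases they form a $C^0$-closed set.*

*Proof.* The first statement is Lohkamp's theorem for scalar curvature [L2]. Suppose that $K$ is not coercive. Then its recession cone contains some $R\ne0$ with $\mathrm{scal}(R)\ge0$.

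If $\mathrm{scal}(R)>0$, averaging over $O(3)$ puts the curvature tensor of the round sphere into the recession cone. This cone would then be all of $\mathscr R_3$, which is excluded.

So $\mathrm{scal}(R)=0$, and the orbit of $R$ has mean zero. It therefore generates a linear subspace inside the recession cone. By irreducibility this subspace is $\{\mathrm{scal}=0\}$. Hence $K=\{\mathrm{scal}\le\kappa\}$ for some $\kappa$. In every other case Theorem 1.4 applies. ∎

## Appendix A. Proof of Lemma 2.1

The function $d=\mathrm{dist}(\cdot,\hat K)$ is convex, $1$-Lipschitz and positively homogeneous of degree one. Average $d\circ A$ against a smooth probability density supported near the identity of $GL(E\oplus\mathbb R)$, and then average over $O(n)$. The result is a convex, invariant, homogeneous function $\tilde d\ge0$. It is smooth away from $0$, is $2$-Lipschitz, and satisfies $|\tilde d-d|\le\eta|\cdot|$.

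Let $|Y|\le C_1\rho(Y)$ on $\hat K$. For $\beta\in[3C_1,4C_1]$ put
$$\psi(Y)=\tilde d(Y)+\eta|Y|-\beta\eta\,\rho(Y).$$
Then (1), (3) and the lower bound in (2) are immediate. Projecting $Y$ to $\hat K$ shows that $\rho(Y)\ge|Y|/C_1-C\,d(Y)$. This gives the upper bound in (2) for small $\eta$. Since $\rho(\pm R_0,0)\ne0$, property (4) holds for all but at most two values of $\beta$. ∎

## Appendix B. Proof of Lemma 2.7

Let $T/2\le t<T$. For every choice of signs, $\sum_j\pm v_j$ solves the backward heat equation and is bounded in absolute value by $v$. By Lemma 2.5, we have $v\le Cv(x,t)$ on $B_t(x,\sqrt{T-t})\times[t,T]$. The interior gradient estimate therefore gives
$$\Big|\nabla\sum_j\pm v_j\Big|(x,t)\le C(T-t)^{-1/2}v(x,t).$$
Choose the signs separately for each vector of an orthonormal basis at $x$. This yields $\sum_j|\nabla v_j|\le C(T-t)^{-1/2}v$.

For $t\le T/2$, apply (2.5) to each $v_j$ and use the maximum principle from time $T/2$. This yields
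$$\sum_j|\nabla v_j|\le CT^{-1/2}(T/t)^{1/16}\,v.$$
Both bounds are at most $C\sqrt t\,\tau v$. ∎
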